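\documentclass{article}
\usepackage[left=3.5cm,right=3.5cm,top=2.5cm,bottom=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\F}{\mathfrak{F}}
\newcommand{\HX}[1][]{\mathbf{H}_{#1}\mathfrak{X}}
\newcommand{\HF}[1][]{\mathbf{H}_{#1}\mathfrak{F}}
\newcommand{\Sm}[1]{\mathrm{S}_{#1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\gd}{gd}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

\newtheorem{thmA}{Theorem}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{quA}[thmA]{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
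\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Kropholler's hierarchy does not stabilize}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that Kropholler's hierarchy grows at every ordinal: for each $\alpha$ there is a torsion-free simple group in $\HF[\alpha+1] \setminus \HF[\alpha]$. Growth was previously known for $\alpha \leq \omega_1$. More generally, the hierarchy over an arbitrary subgroup-closed class either collapses at its first step or never stabilizes. Large groups are unavoidable here: the members of $\HF$ of cardinality at most $\aleph_\omega$ stop at level $\omega_1+2$, whereas those of cardinality $\aleph_{\omega+1}$ reach every successor level below $\omega_{\omega+2}$.

The main tool is a Smith theory for torsion-free groups of arbitrary cardinality. It combines the relative Tarski monsters of Fournier-Facio and Sun with a transfinite Helly theorem and strong colorings of pairs of ordinals. We also show that an abelian group lies in $\HF$ if and only if its cardinality is at most $\aleph_\omega$.
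\end{abstract}

\section{Introduction}

Many groups of infinite cohomological dimension can be taken apart by finite-dimensional means. Kropholler \cite{Kro} made this precise as follows. Start from a class of groups $\HX[0] = \X$. Let $\HX[\alpha+1]$ consist of the groups that act on a finite-dimensional contractible CW-complex with stabilizers in $\HX[\alpha]$, take unions at limit ordinals, and write $\HX$ for the union of all levels. The most important base is the class $\F$ of finite groups. Induction along the levels of $\HF$ underlies the finiteness theorems for groups of type $\mathrm{FP}_\infty$ \cite{Kro, KM}, the absence of jumps in cohomological dimension \cite{Pet}, and much later work, see for instance \cite{ET}.

The definition runs through all ordinals, which raises the basic structural question about it.

\begin{quA}
\label{q:length}
    Is there an ordinal $\alpha$ such that $\HF[\alpha] = \HF$? More generally, at which ordinals can the hierarchy over a class $\X$ stabilize?
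\end{quA}

For a long time it was not known whether $\HF[3] = \HF$. Januszkiewicz, Kropholler and Leary \cite{JKL} then showed that no countable ordinal suffices, using the groups with fixed point properties from \cite{ABJLMS}. Their examples have torsion. Torsion-free examples at all countable levels were found by Fournier-Facio and Sun \cite{FFS}. A free product of such groups lies in $\HF[\omega_1+1] \setminus \HF[\omega_1]$, and as far as we know no group has been placed at a higher level.

Our main result settles Question \ref{q:length} for every subgroup-closed class.

\begin{thmA}[Theorem \ref{thm:length}]
\label{intro:length}
    Let $\X$ be a subgroup-closed class of groups. Then either $\HX = \X$, or $\HX[\alpha] \neq \HX[\alpha+1]$ for every ordinal $\alpha$.
\end{thmA}

\begin{corA}[Theorem \ref{thm:length}]
\label{intro:simple}
    For every ordinal $\alpha$ there exists a torsion-free simple group in $\HF[\alpha+1] \setminus \HF[\alpha]$.
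\end{corA}

One might expect to reach the levels between $\omega_1$ and $\omega_2$ by adapting the countable constructions to groups of cardinality $\aleph_1$. This is impossible. For an infinite cardinal $\kappa$, let $\rho(\kappa)$ be the least ordinal such that every group in $\HF$ of cardinality at most $\kappa$ lies in $\HF[\rho(\kappa)]$.

\begin{thmA}[Theorem \ref{thm:rho}]
\label{intro:rho}
    We have $\rho(\aleph_0) = \omega_1$, and
    \[\rho(\aleph_n) = \omega_1+1 \text{ for } 1 \leq n < \omega, \qquad \rho(\aleph_\omega) = \omega_1 + 2, \qquad \rho(\aleph_{\omega+1}) = \omega_{\omega+2}.\]
\end{thmA}

The first equality is the theorem of \cite{JKL}. So the hierarchy almost stops growing on uncountable groups, and resumes at cardinality $\aleph_{\omega+1}$. Theorem \ref{thm:rho} computes $\rho(\kappa)$ for all $\kappa$ apart from certain successors of singular cardinals. For those we only obtain the value under an additional hypothesis, such as the generalized continuum hypothesis. Everything else in this paper is proved in ZFC.

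\medskip

To show that a group is high in the hierarchy, one must show that a complicated subgroup has a fixed point in every action of a given dimension. The arguments in \cite{JKL, FFS} do this by placing the subgroup inside a finitely generated group, which confines them to countable subgroups. The next theorem has no restriction on cardinality. Its conclusion is the one that Smith theory \cite{Smi} gives, with mod $p$ coefficients, for finite $p$-groups.

\begin{thmA}[Theorem \ref{thm:embedding}]
\label{intro:embedding}
    Let $n \geq 1$. Every torsion-free group $H$ embeds in a torsion-free group $G$ with the following properties.
    \begin{enumerate}[label=(\roman*)]
        \item A $K(G,1)$ is obtained from a $K(H,1)$ by attaching cells of dimension at most $n+3$.
        \item Whenever $G$ acts on an acyclic CW-complex of dimension at most $n$, the fixed point set is acyclic, and in particular non-empty.
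    \end{enumerate}
\end{thmA}

A group that has a fixed point on every finite-dimensional contractible CW-complex is called a \emph{Smith group}. Infinite finitely generated examples were constructed in \cite{ABJLMS}, and torsion-free ones in \cite{FFS}. The cardinalities of Smith groups display the same gap as Theorem \ref{intro:rho}.

\begin{corA}[Corollary \ref{cor:smith}]
\label{intro:smith}
    Every torsion-free group embeds in a torsion-free simple Smith group. The least cardinality of a Smith group that is not finitely generated is $\aleph_{\omega+1}$.
\end{corA}

Finally, the same threshold appears for familiar groups.

\begin{thmA}[Theorem \ref{thm:abelian}]
\label{intro:abelian}
    An abelian group belongs to $\HF$ if and only if its cardinality is at most $\aleph_\omega$.
\end{thmA}

In particular $\HF$ is strictly smaller than the class $\mathbf{L}\HF$ of groups that are locally in $\HF$. Moreover, the additive group $\R$ lies in $\HF$ if and only if $2^{\aleph_0} < \aleph_\omega$, a statement that is independent of ZFC.

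\medskip

Let us describe the proof of Theorem \ref{intro:embedding} and where its ingredients come from. First, we show that the relative Tarski monsters of \cite{FFS} have acyclic fixed point sets in low-dimensional actions, by refining the spectral sequence argument of \cite[Section 5.5]{FFS}. These groups can then take over the role that finite groups play in Helly-type fixed point arguments \cite{Far, ABJLMS}. Second, we prove a Helly theorem for uncountable families of subcomplexes. It rests on Mitchell's computation of the cohomological dimension of an ordinal \cite{Mit}, and this is where $\aleph_\omega$ enters. It provides a point fixed by many of our chosen subgroups, with no control on which ones. Third, we arrange that any large collection of these subgroups generates the whole group. This is a weak form of the J\'onsson property, first realized in an uncountable group by Shelah \cite{She80}. The idea of obtaining such generation properties from strong colorings appears in the work of Po\'or and Rinot \cite{PR}. The passage from fixed point theorems to the hierarchy, by means of free products, follows \cite{JKL}.

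\paragraph{Outline.} Section \ref{sec:prelim} collects elementary facts about the hierarchy and recalls the two results on cardinals that we use. Section \ref{sec:smith} treats countable groups and proves the Helly theorem. In Section \ref{sec:embedding} we prove Theorem \ref{intro:embedding}, together with a version for groups with torsion. The remaining results are deduced in Section \ref{sec:applications}.

\section{Preliminaries}
\label{sec:prelim}

All actions on CW-complexes are admissible: the group permutes the cells, and the stabilizer of a cell fixes it pointwise. Given a field $k$, a complex is \emph{$k$-acyclic} if it has the homology of a point with coefficients in $k$; in particular it is non-empty. A complex is acyclic if and only if it is $k$-acyclic for every field $k$. A well-ordered increasing chain is \emph{continuous} if its term at each limit ordinal is the union of the earlier terms. Cardinals are identified with initial ordinals, $\cf \kappa$ is the cofinality of $\kappa$, and $\kappa^+$ is the successor cardinal. The symbol $\kappa+1$ denotes the successor ordinal.

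\subsection{Kropholler's hierarchy}

Throughout, $\X$ is a non-empty class of groups closed under isomorphisms and subgroups. Then the classes $\HX[\alpha]$ are subgroup-closed, contain the trivial group, and increase with $\alpha$. The \emph{height} of a group $G \in \HX$ is the least $\alpha$ such that $G \in \HX[\alpha]$. It is either zero or a successor ordinal.

\begin{lemma}
\label{lem:freeproduct}
    The free product of any set of groups in $\HX[\alpha]$ lies in $\HX[\alpha+1]$.
\end{lemma}

\begin{proof}
    It acts on a tree with stabilizers that are trivial or conjugate to a factor.
\end{proof}

\begin{lemma}
\label{lem:upper}
    Let $\kappa$ be an infinite cardinal. Every group $G \in \HX$ with $|G| \leq \kappa$ has height less than $\kappa^+$.
\end{lemma}

\begin{proof}
    We argue by induction on the height, which we may assume is positive. Let $G$ act on a finite-dimensional contractible complex $X$ with stabilizers of smaller height, and fix a contraction of $X$. The track of each closed cell under the contraction lies in a finite subcomplex. Start from a vertex and alternately close up under the action and under taking these subcomplexes, countably many times. This gives an invariant contractible subcomplex with at most $\kappa$ cells. By induction its stabilizers have heights less than $\kappa^+$. Since $\kappa^+$ is regular, these heights are bounded by some $\beta < \kappa^+$, and so $G \in \HX[\beta+1]$.
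\end{proof}

\subsection{Relative dimension}

For groups $H \leq G$, we write $\gd(G,H) \leq m$ if the inclusion is realized by a CW-pair $(BG, BH)$ of classifying spaces such that all cells of $BG$ outside $BH$ have dimension at most $m$.

\begin{lemma}
\label{lem:relative}
    Let $m \geq 2$.
    \begin{enumerate}[label=(\roman*)]
        \item\label{rel:amalgam} If $C$ is a subgroup of both $H$ and $M$, and $\gd(M,C) \leq m$, then $\gd(H \ast_C M, H) \leq m$.
        \item\label{rel:hnn} If $G$ is an HNN extension of $H$ along a free subgroup, possibly trivial, then $\gd(G,H) \leq 2$.
        \item\label{rel:chain} If $G$ is the union of a continuous chain $(G_\xi)$ with $\gd(G_{\xi+1}, G_\xi) \leq m$ for all $\xi$, then $\gd(G, G_0) \leq m$.
        \item\label{rel:height} If $\gd(G,H) \leq m$ and $H \in \HX$ has positive height, then $G \in \HX$ has the same height.
    \end{enumerate}
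\end{lemma}

\begin{proof}
    For \ref{rel:amalgam}, take any classifying space $BH$ and glue $BM$ to it along a cellular map $BC \to BH$ that realizes the inclusion. The result is a homotopy pushout of aspherical spaces along $\pi_1$-injective maps, so it is aspherical \cite[II.7]{Bro}. The case $C = H$ shows that the model $BH$ in the definition can be prescribed in advance. Hence in \ref{rel:chain} we can build an increasing chain of classifying spaces, taking unions at limit ordinals. For \ref{rel:hnn}, attach the cylinder over a wedge of circles to $BH$.

    For \ref{rel:height}, let $H$ have height $\beta+1$, and let it act on a finite-dimensional contractible complex $X$ with stabilizers in $\HX[\beta]$. Choose a cellular $H$-map $EH \to X$, where $EH$ is the universal cover of $BH$. The universal cover $EG$ of $BG$ contains $G \times_H EH$ as a subcomplex. Glue $EG$ to $G \times_H X$ along the induced map $G \times_H EH \to G \times_H X$. This map is a non-equivariant homotopy equivalence, so the resulting $G$-complex is contractible. It consists of $G \times_H X$ and of free cells of dimension at most $m$. Thus $G \in \HX[\beta+1]$, and $G \notin \HX[\beta]$ because $G$ contains $H$.
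\end{proof}

We will use without comment that amalgams, HNN extensions and increasing unions of torsion-free groups are torsion-free.

\begin{lemma}
\label{lem:twoclasses}
    Every non-trivial torsion-free group $H$ embeds in a torsion-free simple group $G$ with $|G| = |H|$ and $\gd(G,H) \leq 2$.
\end{lemma}

\begin{proof}
    The classical construction of \cite{HNN} embeds $H$ in a group of the same cardinality in which all non-trivial elements are conjugate. It consists of a continuous chain of HNN extensions along infinite cyclic subgroups, so Lemma \ref{lem:relative} applies.
\end{proof}

\subsection{Directed unions}

The next lemma is the source of our upper bounds. It is well known, see \cite{DKLT, LW}, and we include the short proof.

\begin{lemma}
\label{lem:directed}
    Let $m < \omega$, and let $G$ be the union of a directed family $\mathcal G$ of at most $\aleph_m$ subgroups. Then $G$ acts on a contractible complex of dimension at most $m+1$ in such a way that every stabilizer is contained in a member of $\mathcal G$.
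\end{lemma}

\begin{proof}
    Let $\mathcal F$ be the family of all subgroups of members of $\mathcal G$. By directedness, it is closed under conjugation. We construct a model of dimension at most $m+1$ for $E_{\mathcal F}G$, that is, a $G$-complex with stabilizers in $\mathcal F$ in which each member of $\mathcal F$ has contractible fixed point set. If $m = 0$, choose a cofinal sequence $P_0 \leq P_1 \leq \cdots$ in $\mathcal G$, and take the tree with vertex set $\bigsqcup_i G/P_i$ in which $gP_i$ is joined to $gP_{i+1}$.

    If $m > 0$, write $\mathcal G$ as the union of a continuous chain $(\mathcal G_\xi)_{\xi < \omega_m}$ of directed subfamilies of size at most $\aleph_{m-1}$. Let $G_\xi$ and $\mathcal F_\xi$ be the corresponding groups and families. By induction they have models $E_\xi$ of dimension at most $m$. We build an increasing chain of models $X_\xi$ of dimension at most $m+1$. Put $X_0 = E_0$, and let $X_{\xi+1}$ be the double mapping cylinder of cellular classifying maps
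    \[G_{\xi+1} \times_{G_\xi} X_\xi \longleftarrow G_{\xi+1} \times_{G_\xi} E_\xi \longrightarrow E_{\xi+1}.\]
    The left map is an equivariant homotopy equivalence, so $X_{\xi+1}$ is equivariantly homotopy equivalent to $E_{\xi+1}$. Stabilizers of old cells do not change. At a limit $\delta \leq \omega_m$, put $X_\delta = \bigcup_{\xi < \delta} X_\xi$. The fixed point set of a member of $\bigcup_{\xi<\delta}\mathcal F_\xi$ is then an increasing union of contractible subcomplexes, so it is contractible. The complex $X_{\omega_m}$ is the required model.
\end{proof}

\subsection{Inverse systems and colorings}

Let $\lambda$ be an infinite regular cardinal and $k$ a field. An \emph{inverse system over $\lambda$} consists of $k$-vector spaces $V(\xi)$ for $\xi < \lambda$, with compatible maps $V(\eta) \to V(\xi)$ for $\xi \leq \eta$. These form an abelian category. For $\beta < \lambda$, let $P_\beta$ be the system equal to $k$ at all $\xi \leq \beta$, with identity maps, and zero afterwards. It is projective, since $\Hom(P_\beta, V) = V(\beta)$. We write $\underline k$ for the constant system.

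\begin{theorem}[Mitchell \cite{Mit}]
\label{thm:mitchell}
    The projective dimension of $\underline k$ equals $m+1$ if $\lambda = \aleph_m$ with $m < \omega$, and is infinite if $\lambda > \aleph_\omega$.
\end{theorem}

We call an uncountable regular cardinal $\lambda$ \emph{colorful} if there is a function $c$, from pairs $\xi < \eta < \lambda$ to $\lambda$, that takes all values on the pairs from any subset of $\lambda$ of cardinality $\lambda$. In partition notation, $\lambda \nrightarrow [\lambda]^2_\lambda$.

\begin{theorem}
\label{thm:colorful}
    The following cardinals are colorful.
    \begin{enumerate}[label=(\roman*)]
        \item The successor of any infinite regular cardinal \textup{(Todor\v{c}evi\'c \cite{Tod})}.
        \item The cardinal $\aleph_{\omega+1}$ \textup{(Shelah \cite[Chapter II]{She94}, see also \cite{Eis})}.
        \item The successor of any infinite cardinal $\mu$ with $2^\mu = \mu^+$ \textup{(Erd\H{o}s--Hajnal--Rado \cite{EHR})}.
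    \end{enumerate}
\end{theorem}

Only the first item is needed for Theorems \ref{intro:length} and \ref{intro:embedding}.

\section{Smith theory without torsion}
\label{sec:smith}

From now on $n$ denotes a positive integer, unless stated otherwise.

\begin{definition}
    A group $G$ has \emph{property $\Sm{n}$} if, for every field $k$ and every action of $G$ on a $k$-acyclic complex $X$ of dimension at most $n$, the fixed point set $X^G$ is $k$-acyclic.
\end{definition}

\subsection{Countable groups}

We use the following case of the main construction of Fournier-Facio and Sun.

\begin{theorem}[{\cite[Theorem 4.1]{FFS}}]
\label{thm:ffs}
    Let $C$ be a countable torsion-free group, and let $V$ be a closed orientable hyperbolic manifold of dimension at least $2$. Then $C$ embeds as a malnormal subgroup in a finitely generated torsion-free group $M$ such that:
    \begin{enumerate}[label=(\roman*)]
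        \item each proper subgroup of $M$ is cyclic or conjugate into $C$;
        \item\label{ffs:cells} a $K(M,1)$ is obtained by attaching $2$-cells to the wedge of a $K(C,1)$, the manifold $V$, and a collection of circles.
    \end{enumerate}
\end{theorem}

In their notation we take $H_1 = C$ and $L_1 = \pi_1(V)$, with all other $H_i$ trivial and all other $L_i$ free. Item \ref{ffs:cells} is established in their proof, where it is used to derive the homological part of their statement.

\begin{proposition}
\label{prop:countable}
    Every countable torsion-free group $C$ embeds in a finitely generated torsion-free group $M$ with property $\Sm{n}$ and $\gd(M,C) \leq n+3$.
\end{proposition}

\begin{proof}
    Apply Theorem \ref{thm:ffs} with $\dim V = n+3$. The bound on the relative dimension is immediate. Fix a field $k$, and let $\Delta$ be the kernel of the augmentation $k[M/C] \to k$. By Shapiro's Lemma there is an exact sequence
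    \[H_{n+3}(C;k) \longrightarrow H_{n+3}(M;k) \longrightarrow H_{n+2}(M;\Delta).\]
    By \ref{ffs:cells}, the middle term is $H_{n+3}(C;k) \oplus H_{n+3}(V;k)$. Therefore
    \begin{equation}
    \label{eq:nonzero}
        H_{n+2}(M;\Delta) \neq 0.
    \end{equation}
    On the other hand,
    \begin{equation}
    \label{eq:proper}
        H_q(P;\Delta) = 0 \quad \text{for all } q \geq 2 \text{ and all proper subgroups } P < M.
    \end{equation}
    This is clear if $P$ is cyclic. Otherwise $P$ fixes a point of $M/C$, and by malnormality it acts freely on the remaining points. Then $\Delta$ is a free $kP$-module.

    Now let $M$ act on a $k$-acyclic complex $X$ of dimension at most $n$. We take chains and tensor products over $k$, and consider the homology of $M$ with coefficients in the complex $C_*(X, X^M) \otimes \Delta$ \cite[VII.5]{Bro}. It is the limit of a spectral sequence whose term $E^1_{pq}$ is the sum of the groups $H_q(M_e;\Delta)$, where $e$ runs over orbit representatives of the $p$-cells outside $X^M$, and $M_e$ is the stabilizer of $e$. By \eqref{eq:proper}, it vanishes in all degrees at least $n+2$.

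    Since $X$ is $k$-acyclic, the short exact sequence
    \[0 \to \widetilde C_*(X^M) \to \widetilde C_*(X) \to C_*(X,X^M) \to 0\]
    has an acyclic middle term. Here $\widetilde C_*$ denotes augmented chains, so that $\widetilde H_{-1}(\emptyset;k) = k$. The action on $\widetilde C_*(X^M)$ is trivial, and the K\"unneth formula gives
    \[H_{j+1}\big(M; C_*(X,X^M) \otimes \Delta\big) \cong \bigoplus_{a+b = j} \widetilde H_a(X^M;k) \otimes H_b(M;\Delta).\]
    Take $b = n+2$ and any $a \geq -1$. The left-hand side vanishes, so \eqref{eq:nonzero} implies that $\widetilde H_a(X^M;k) = 0$.
\end{proof}

\subsection{A transfinite Helly theorem}

For an ordinal $\xi$, we abbreviate the index $\{\xi\}$ to $\xi$.

\begin{theorem}
\label{thm:helly}
    Let $\lambda \geq \aleph_n$ be a regular cardinal, and let $X$ be a $k$-acyclic complex of dimension at most $n$. For each non-empty finite set $s \subset \lambda$, let $Y_s \subseteq X$ be a $k$-acyclic subcomplex, such that $Y_s \subseteq Y_t$ whenever $t \subseteq s$. Put $A = \bigcap_s Y_s$. Suppose that every cell that lies in $Y_\xi$ for $\lambda$ many $\xi$ belongs to $A$. Then $A$ is $k$-acyclic.
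\end{theorem}

\begin{proof}
    All chains have coefficients in $k$. For each cell $e$ outside $A$, put
    \[b(e) = \sup \{ \xi : e \subseteq Y_\xi \},\]
    where $\sup \emptyset = 0$. By hypothesis and regularity, $b(e) < \lambda$. Let $C(\xi) \subseteq C_*(X,A)$ be the span of the cells with $b(e) \geq \xi$. If $e'$ occurs in the boundary of $e$, then $b(e') \geq b(e)$, so $C(\xi)$ is a subcomplex. As $\xi$ varies we obtain a chain complex $C$ of inverse systems over $\lambda$. In degree $j$ it is the direct sum of the $P_{b(e)}$ over the $j$-cells $e$ outside $A$. Thus $C$ is a complex of projectives concentrated in degrees $0, \dots, n$.

    Next, let $D(\xi)$ be the total complex of the double complex
    \[D_{pq}(\xi) = \bigoplus_{\substack{|s| = p+1 \\ \min s \geq \xi}} C_q(Y_s, A),\]
    whose horizontal differential is the alternating sum of the inclusions obtained by deleting one element of $s$. Summing the inclusions on the column $p=0$ defines chain maps
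    \begin{equation}
    \label{eq:retract}
        D(\xi) \longrightarrow C(\xi) \longrightarrow C_*(X,A),
    \end{equation}
    which are natural in $\xi$. We claim that the composite is a quasi-isomorphism. Indeed, each map $C_*(Y_s, A) \to C_*(X,A)$ is a quasi-isomorphism, so we may replace every $Y_s$ by $X$ in the definition of $D(\xi)$. This gives the tensor product of $C_*(X,A)$ with the chain complex of the full simplex on the vertex set $\lambda \setminus \xi$. The simplex is contractible, which proves the claim.

    By \eqref{eq:retract}, the constant complex $C_*(X,A)$ is a retract of $C$ in the derived category of inverse systems. Suppose that $H_j(X,A;k) \neq 0$ for some $j \geq 0$. As $k$ is a field, the system $\underline k$ placed in degree $j$ is then a retract of $C$ as well. It follows that $\Ext^i(\underline k, -) = 0$ for $i > n-j$, so $\underline k$ has projective dimension at most $n$. This contradicts Theorem \ref{thm:mitchell}. Hence $H_*(X,A;k) = 0$, and $A$ is $k$-acyclic.
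\end{proof}

\begin{corollary}
\label{cor:chain}
    Let $\lambda \geq \aleph_n$ be regular, and let $G$ be the union of an increasing chain of subgroups $(G_\xi)_{\xi < \lambda}$. If $G_\xi$ has property $\Sm{n}$ for a cofinal set of $\xi$, then so does $G$.
\end{corollary}

\begin{proof}
    Passing to a cofinal subchain, we may assume that all $G_\xi$ have property $\Sm{n}$. Given an action on $X$, apply Theorem \ref{thm:helly} to $Y_s = X^{G_{\max s}}$.
\end{proof}

\section{An embedding theorem}
\label{sec:embedding}

To keep track of cardinalities, we make the following definition.

\begin{definition}
    An infinite cardinal $\kappa$ is \emph{$n$-good} if every torsion-free group $H$ with $|H| \leq \kappa$ embeds in a torsion-free group $G$ with property $\Sm{n}$, such that $|G| \leq \kappa$ and $\gd(G,H) \leq n+3$. It is \emph{good} if it is $n$-good for all $n$.
\end{definition}

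\begin{theorem}[Theorem \ref{intro:embedding}]
\label{thm:embedding}
    The following cardinals are $n$-good.
    \begin{enumerate}[label=(\roman*)]
        \item\label{emb:countable} The cardinal $\aleph_0$.
        \item\label{emb:colorful} Every colorful cardinal $\lambda \geq \aleph_n$.
        \item\label{emb:limit} Every cardinal $\kappa$ with $\cf \kappa \geq \aleph_n$ that is either a limit cardinal or the successor of an $n$-good cardinal.
    \end{enumerate}
    In particular, there are arbitrarily large good cardinals.
\end{theorem}

Item \ref{emb:countable} is Proposition \ref{prop:countable}, and the last sentence follows from \ref{emb:colorful} and Theorem \ref{thm:colorful}. We prove the other two items in the next two subsections.

\subsection{Colorful cardinals}

Let $\lambda \geq \aleph_n$ be colorful, and let $H$ be a torsion-free group with $|H| \leq \lambda$. Composing with a bijection, we take the coloring $c$ to have values in $\lambda \times \lambda$. We construct a continuous chain $(G_\eta)_{\eta \leq \lambda}$ of torsion-free groups of cardinality at most $\lambda$, with $G_0 = H$. Along with it we choose elements $a_\eta, t_\eta, u_\eta \in G_{\eta+1}$, and a countable subgroup $M_s \leq G_{\max s + 1}$ for each non-empty finite set $s \subset \lambda$. The elements $a_\xi$ with $\xi < \eta$ will form a basis of a free subgroup $F_\eta \leq G_\eta$. As soon as $G_\eta$ is defined, we fix a surjection $e_\eta \colon \lambda \to G_\eta$.

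Suppose that $G_\eta$ has been constructed. For each $\xi < \eta$, write $c(\xi,\eta) = (\beta,\gamma)$ and set
\[g_{\xi,\eta} = \begin{cases} e_\beta(\gamma), & \text{if } \beta \leq \eta, \\ 1, & \text{otherwise.} \end{cases}\]
This is an element of $G_\eta$. We obtain $G_{\eta+1}$ in two steps.

\medskip

\emph{Step 1.} Form the free product $G_\eta \ast \langle u_\eta \rangle$ with an infinite cyclic group. It contains the free product $G_\eta \ast u_\eta F_\eta u_\eta^{-1}$. The projection onto the second factor sends the elements $g_{\xi,\eta} u_\eta a_\xi u_\eta^{-1}$, for $\xi < \eta$, to a free basis. So these elements freely generate a free group, and we can form the HNN extension with stable letter $t_\eta$ and relations
\begin{equation}
\label{eq:relation}
    t_\eta a_\xi t_\eta^{-1} = g_{\xi,\eta} \, u_\eta a_\xi u_\eta^{-1} \qquad (\xi < \eta).
\end{equation}
Then take the free product with an infinite cyclic group $\langle a_\eta \rangle$.

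\medskip

\emph{Step 2.} Well-order the finite sets $s$ with $\max s = \eta$ so that sets with fewer elements come first, and treat them one at a time, taking unions at limits. When we reach $s$, the groups $M_r$ for $\emptyset \neq r \subsetneq s$ have already been defined. Let
\[C_s = \big\langle a_\eta, \, t_\eta, \, u_\eta, \, M_r : \emptyset \neq r \subsetneq s \big\rangle.\]
This is a countable torsion-free subgroup of the group built so far. By Proposition \ref{prop:countable}, it embeds in a countable torsion-free group $M_s$ with property $\Sm{n}$ and $\gd(M_s, C_s) \leq n+3$. Amalgamate the current group with $M_s$ along $C_s$. Let $G_{\eta+1}$ be the group obtained after all these sets have been treated.

\medskip

This completes the recursion. The group $G = G_\lambda$ is torsion-free of cardinality $\lambda$, and $\gd(G,H) \leq n+3$ by Lemma \ref{lem:relative}.

\begin{lemma}
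\label{lem:jonsson}
    If $I \subseteq \lambda$ has cardinality $\lambda$, then the groups $M_\xi$ with $\xi \in I$ generate $G$.
\end{lemma}

\begin{proof}
    Any $g \in G$ has the form $e_\beta(\gamma)$ with $\beta, \gamma < \lambda$. The set $I \setminus \beta$ has cardinality $\lambda$, so it contains ordinals $\xi < \eta$ with $c(\xi,\eta) = (\beta,\gamma)$. Then $g = g_{\xi,\eta}$. By \eqref{eq:relation}, this element is a word in $a_\xi \in M_\xi$ and $t_\eta, u_\eta \in M_\eta$.
\end{proof}

Now let $G$ act on a $k$-acyclic complex $X$ of dimension at most $n$, and put $Y_s = X^{M_s}$. These subcomplexes are $k$-acyclic, and $Y_s \subseteq Y_r$ for $r \subseteq s$. By Lemma \ref{lem:jonsson}, their intersection is $X^G$, and it contains every cell that lies in $\lambda$ many of the $Y_\xi$. Theorem \ref{thm:helly} shows that $X^G$ is $k$-acyclic. So $G$ has property $\Sm{n}$, which proves \ref{emb:colorful}.

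\subsection{Other cardinals}

Let $\kappa$ be as in \ref{emb:limit}. Every cardinal $\mu < \kappa$ is bounded above by an $n$-good cardinal less than $\kappa$. This is the hypothesis in the successor case. In the limit case $\kappa > \aleph_\omega$, and by \ref{emb:colorful} we can take the double successor of $\max\{\mu, \aleph_n\}$.

Let $H$ be torsion-free with $|H| \leq \kappa$, and write it as the union of an increasing chain $(H_i)_{i < \cf \kappa}$ of subgroups of cardinality less than $\kappa$. Define a continuous chain by $G_0 = H$ and
\[G_{i+1} = G_i \ast_{C_i} M_i, \qquad C_i = \langle H_i, \, M_j : j < i \rangle.\]
Here $M_i$ is a torsion-free group with property $\Sm{n}$ that contains $C_i$ and satisfies $|M_i| < \kappa$ and $\gd(M_i, C_i) \leq n+3$. It exists because $i < \cf \kappa$ implies $|C_i| < \kappa$. The union $G$ of the $G_i$ satisfies $|G| \leq \kappa$ and $\gd(G,H) \leq n+3$. It is also the increasing union of the $M_i$, so it has property $\Sm{n}$ by Corollary \ref{cor:chain}. This finishes the proof of Theorem \ref{thm:embedding}. \qed

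\subsection{Groups with torsion}

For Theorem \ref{intro:length} we must allow the given group to have torsion. We reduce to the torsion-free case using a finite Helly theorem.

\begin{lemma}
\label{lem:finitehelly}
    Let $X$ be a complex of dimension at most $n$, and let $J = \{0, \dots, n+2\}$. For $\emptyset \neq s \subsetneq J$, let $Y_s \subseteq X$ be acyclic subcomplexes with $Y_s \subseteq Y_t$ whenever $t \subseteq s$. Then $\bigcap_{j \in J} Y_j \neq \emptyset$.
\end{lemma}

\begin{proof}
    Suppose otherwise, and let $Z = \bigcup_{j} Y_j$. Consider the inclusion of double complexes
    \[\bigoplus_{|s| = p+1} C_q(Y_s) \longrightarrow \bigoplus_{|s| = p+1} C_q\Big(\bigcap_{j \in s} Y_j\Big),\]
    where $s$ ranges over the non-empty proper subsets of $J$. Since the full intersection is empty, the target is the Mayer--Vietoris double complex of the cover of $Z$ by the $Y_j$, so it computes $H_*(Z)$ \cite[VII.4]{Bro}. Both total complexes map, by augmentation, to the chain complex of the boundary of the simplex on $J$. For the source this map is a quasi-isomorphism, as the $Y_s$ are acyclic. Hence $H_{n+1}(Z)$ surjects onto $H_{n+1}(S^{n+1})$, which is impossible because $\dim Z \leq n$.
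\end{proof}

\begin{theorem}
\label{thm:elliptic}
    Let $\kappa$ be $n$-good, and let $H$ be any group with $|H| \leq \kappa$. Then $H$ embeds in a group $G$ with $|G| \leq \kappa$ and $\gd(G,H) \leq n+3$, such that $H$ fixes a point in every action of $G$ on an acyclic complex of dimension at most $n$. If $H$ is torsion-free, then so is $G$.
\end{theorem}

\begin{proof}
    Let $J = \{0, \dots, n+2\}$, and set
    \[G_0 = \big\langle H, \; y_{h,j} \;\; (h \in H, \, j \in J) \;\big|\; y_{h,0} \, y_{h,1} \cdots y_{h,n+2} = h \;\; (h \in H) \big\rangle.\]
    For $s \subseteq J$, let $F_s$ be the subgroup generated by the $y_{h,j}$ with $h \in H$ and $j \in s$. For any $j$, eliminating the generators $y_{h,j}$ shows that $G_0$ is the free product of $H$ and the free group $F_{J \setminus \{j\}}$. In particular, $F_s$ is free for every proper subset $s$.

    List the non-empty proper subsets of $J$ as $s_1, \dots, s_N$, in order of non-decreasing size. For $s = s_i$, define recursively
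    \[C_s = \langle F_s, \, M_t : \emptyset \neq t \subsetneq s \rangle \leq G_{i-1}, \qquad G_i = G_{i-1} \ast_{C_s} M_s,\]
    where $M_s \geq C_s$ is a torsion-free group with property $\Sm{n}$, such that $|M_s| \leq \kappa$ and $\gd(M_s,C_s) \leq n+3$.

    For $M_s$ to exist, we need $C_s$ to be torsion-free. For $l < i$, let $K_l \leq G_l$ be generated by $F_s$ and by those $M_{s_m}$ with $m \leq l$ and $s_m \subset s$. Thus $K_0 = F_s$ and $K_{i-1} = C_s$. If $s_l \not\subset s$, then $K_l = K_{l-1}$. If $s_l \subset s$, then $C_{s_l} \leq K_{l-1} \leq G_{l-1}$, and the normal form theorem for amalgams gives $K_l = K_{l-1} \ast_{C_{s_l}} M_{s_l}$. So each $K_l$ is torsion-free, as required.

    The group $G = G_N$ has the stated cardinality and relative dimension, and it is torsion-free if $H$ is. Let it act on an acyclic complex $X$ of dimension at most $n$. Lemma \ref{lem:finitehelly}, applied to $Y_s = X^{M_s}$, gives a point fixed by all the $M_j$. It is fixed by all the $y_{h,j}$, and hence by $H$.
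\end{proof}

\section{Applications}
\label{sec:applications}

\subsection{The length of the hierarchy}

Theorem \ref{thm:elliptic} allows us to climb one level, starting from a group of any cardinality.

\begin{proposition}
\label{prop:step}
    Let $H \in \HX$ have height $\beta+1$. For each $n \geq 1$, let $\kappa_n \geq |H|$ be an $n$-good cardinal. Then there is a group $G \in \HX$ of height $\beta+2$ with $|G| \leq \sup_n \kappa_n$. It is torsion-free if $H$ is.
\end{proposition}

\begin{proof}
    Let $G_n \geq H$ be given by Theorem \ref{thm:elliptic} for $n$ and $\kappa_n$, and let $G$ be the free product of the $G_n$. Each $G_n$ has height $\beta+1$ by Lemma \ref{lem:relative}\ref{rel:height}, so $G \in \HX[\beta+2]$ by Lemma \ref{lem:freeproduct}.

    Suppose that $G \in \HX[\beta+1]$. Then $G$ acts with stabilizers in $\HX[\beta]$ on a contractible complex of dimension at most $n$, for some $n$. The copy of $H$ in $G_n$ fixes a point. Since $\HX[\beta]$ is subgroup-closed, it contains $H$, a contradiction.
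\end{proof}

\begin{proposition}
\label{prop:allheights}
    Let $\kappa$ be good, and suppose that some group $H \in \HX$ of height $1$ has cardinality at most $\kappa$. Then for every $\alpha < \kappa^+$ there is a group of height $\alpha+1$ and cardinality at most $\kappa$. If $H$ is torsion-free, this group can be chosen torsion-free and simple.
\end{proposition}

\begin{proof}
    We use induction on $\alpha$, starting from $H$. The successor step is Proposition \ref{prop:step}. If $\alpha$ is a limit ordinal, take the free product of the groups constructed for all $\beta < \alpha$. It has cardinality at most $\kappa$, and it lies in $\HX[\alpha+1]$ by Lemma \ref{lem:freeproduct}. It lies in no $\HX[\beta]$ with $\beta < \alpha$, so it does not lie in $\HX[\alpha]$. Both steps preserve torsion-freeness. In that case Lemmas \ref{lem:twoclasses} and \ref{lem:relative}\ref{rel:height} provide simple groups of the same heights and cardinalities.
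\end{proof}

\begin{theorem}[Theorem \ref{intro:length} and Corollary \ref{intro:simple}]
\label{thm:length}
    If $\HX \neq \X$, then $\HX[\alpha+1] \setminus \HX[\alpha]$ is non-empty for every ordinal $\alpha$. If $\HX \setminus \X$ contains a torsion-free group, as it does for $\X = \F$, then each of these classes contains a torsion-free simple group.
\end{theorem}

\begin{proof}
    Let $H$ be a group of least positive height, chosen among torsion-free groups in the second case. It acts on a finite-dimensional contractible complex with stabilizers of smaller height. By minimality these lie in $\X$, so $H$ has height $1$. Given $\alpha$, Theorem \ref{thm:embedding} provides a good cardinal $\kappa \geq \max\{|H|, |\alpha|\}$, and Proposition \ref{prop:allheights} applies.
\end{proof}

\subsection{Height and cardinality}

In this subsection $\X = \F$. Recall that $\rho(\kappa)$ is the supremum of the heights of the groups in $\HF$ of cardinality at most $\kappa$.

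\begin{theorem}[Theorem \ref{intro:rho}]
\label{thm:rho}
    Let $\kappa$ be an infinite cardinal. If $\kappa = \mu^+$ with $\cf \mu < \aleph_\omega < \mu$, assume in addition that $\kappa$ is colorful, for example that $2^\mu = \mu^+$. Then
    \[\rho(\kappa) = \begin{cases}
        \kappa^+, & \text{if } \kappa = \aleph_0 \text{ or } \cf \kappa > \aleph_\omega, \\
        \omega_1+1, & \text{if } \aleph_0 < \kappa < \aleph_\omega, \\
        \omega_1+2, & \text{if } \kappa = \aleph_\omega, \\
        \kappa+1, & \text{if } \cf \kappa < \aleph_\omega < \kappa.
    \end{cases}\]
\end{theorem}

\begin{proof}
    In the first case, by Lemma \ref{lem:upper} and Proposition \ref{prop:allheights} applied to $H = \Z$, it suffices to check that $\kappa$ is good. Theorem \ref{thm:embedding} gives this directly if $\kappa$ is $\aleph_0$ or an uncountable limit cardinal. So let $\kappa = \mu^+$. If $\mu$ is singular with $\cf \mu > \aleph_\omega$, then $\mu$ is good, and hence so is $\kappa$. In all other cases $\kappa$ is colorful, by Theorem \ref{thm:colorful} or by assumption.

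    Next let $\aleph_0 < \kappa < \aleph_\omega$. By Lemma \ref{lem:directed}, applied to the family of finitely generated subgroups, a group $G \in \HF$ of cardinality at most $\kappa$ acts on a finite-dimensional contractible complex with countable stabilizers. These lie in $\HF[\omega_1]$ by Lemma \ref{lem:upper}, so $G \in \HF[\omega_1+1]$. Conversely, let $H$ be a free product of countable groups of heights $\alpha+1$, one for each $\alpha < \omega_1$. It has cardinality $\aleph_1$ and height $\omega_1+1$.

    In the last two cases, a group of cardinality at most $\kappa$ is the union of a chain of length $\cf \kappa$ of subgroups of cardinality less than $\kappa$. By Lemma \ref{lem:directed}, it acts on a finite-dimensional contractible complex with stabilizers of cardinality less than $\kappa$. For $\kappa = \aleph_\omega$ this gives $\rho(\kappa) \leq \omega_1+2$. Equality follows from Proposition \ref{prop:step}, applied to the group $H$ above with $\kappa_n = \aleph_n$. For $\kappa > \aleph_\omega$, the stabilizers have height less than $\kappa$ by Lemma \ref{lem:upper}, since $\kappa$ is a limit cardinal. Hence $\rho(\kappa) \leq \kappa+1$. Good cardinals are cofinal in $\kappa$, so for each $\alpha < \kappa$ there is a group of height $\alpha+1$ and cardinality less than $\kappa$. Their free product has cardinality $\kappa$ and height $\kappa+1$.
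\end{proof}

\begin{remark}
    By Lemma \ref{lem:twoclasses}, the same values are obtained if one only considers torsion-free simple groups. We do not know whether the additional assumption in Theorem \ref{thm:rho} can be removed.
\end{remark}

\subsection{Smith groups}

Say that a group has the \emph{fixed point property in dimension $n$} if it fixes a point whenever it acts on a contractible complex of dimension at most $n$. The first item below shows that the bound $\lambda \geq \aleph_n$ in Theorem \ref{thm:embedding} is optimal.

\begin{corollary}[Corollary \ref{intro:smith}]
\label{cor:smith}
    \leavevmode
    \begin{enumerate}[label=(\roman*)]
        \item For $1 \leq m < \omega$, a group of cardinality $\aleph_m$ with the fixed point property in dimension $n$ exists if and only if $n \leq m$. In that case there is one of geometric dimension at most $n+3$.
        \item A Smith group is either finitely generated, or its cardinality has cofinality greater than $\aleph_\omega$.
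        \item Let $\kappa$ be an uncountable good cardinal, for instance $\aleph_{\omega+1}$. Every torsion-free group $H$ with $|H| \leq \kappa$ embeds in a torsion-free simple group of cardinality $\kappa$ that has property $\Sm{n}$ for all $n$.
    \end{enumerate}
\end{corollary}

\begin{proof}
    An uncountable group whose cardinality has cofinality $\aleph_m$ is the union of a chain of $\aleph_m$ proper subgroups. The same is true, with $m = 0$, of a countable group that is not finitely generated. For $m < \omega$, Lemma \ref{lem:directed} then gives an action without a global fixed point on a contractible complex of dimension at most $m+1$. This proves (ii) and one direction of (i). For the other direction, apply Theorem \ref{thm:embedding}\ref{emb:colorful} to a free group of rank $\aleph_m$.

    For (iii), we may assume that $|H| = \kappa$, by taking a free product with a free group. By (i) we have $\kappa \geq \aleph_\omega$, and the previous paragraph excludes $\kappa = \aleph_\omega$. Build a continuous chain of length $\aleph_{\omega+1}$ of torsion-free groups of cardinality $\kappa$, starting at $H$. Using Lemma \ref{lem:twoclasses} and the goodness of $\kappa$, arrange that cofinally many terms are simple and that, for each $n$, cofinally many terms have property $\Sm{n}$. The union is simple of cardinality $\kappa$, and it has property $\Sm{n}$ for all $n$ by Corollary \ref{cor:chain}.
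\end{proof}

\subsection{Abelian groups}

Free abelian groups have no non-trivial subgroups with fixed point properties, so Theorem \ref{thm:helly} does not apply to them. We use instead a descent on dimension and cofinality, modeled on the arguments of Osofsky \cite{Oso} and Mitchell \cite{Mit}.

Fix a non-trivial cyclic group $C$. For a set of ordinals $I$, write $A_I = \bigoplus_{\xi \in I} C$, with multiplicative notation. If $\delta$ is a limit ordinal, a subgroup of $A_\delta$ is \emph{bounded} if it is contained in $A_\xi$ for some $\xi < \delta$. Note that a finite-index subgroup of an unbounded subgroup is unbounded. A \emph{based complex} over a group is a $\Z$-graded chain complex of modules over that group, with a homogeneous $\Z$-basis that the group permutes. We denote by $B(A)$ the homogeneous standard resolution of a group $A$, which in degree $j$ has basis $A^{j+1}$, and we view the trivial module $\Z$ as a complex in degree zero.

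\begin{lemma}
\label{lem:descent}
    Let $n \geq 0$, and let $\lambda \geq \aleph_n$ be regular. Let $D$ be a based complex over $A_\lambda$ that vanishes in degrees above $n$. Suppose that there are equivariant chain maps
    \[B(A_\lambda) \xrightarrow{\ \phi\ } D \xrightarrow{\ \eps\ } \Z\]
    with non-zero composite. Then some basis element of $D$ has an unbounded stabilizer.
\end{lemma}

\begin{proof}
    We use induction on $n$. If $n = 0$, then $\phi(1)$ is a non-zero invariant element of $D_0$, because $D_1 = 0$. The basis elements in its support have finite orbits, and hence unbounded stabilizers.

    Let $n \geq 1$, and suppose that all stabilizers are bounded. For $\xi < \lambda$, let $\Omega_\xi$ be the smallest set of basis elements that spans a subcomplex containing $\phi(B(A_\xi))$. These sets form a continuous chain, and $\Omega_\xi$ is $A_\xi$-invariant of cardinality less than $\lambda$. The set
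    \[\{ a \in A_\lambda : a \Omega_\xi \cap \Omega_\xi \neq \emptyset \}\]
    is a union of fewer than $\lambda$ cosets of bounded subgroups. So it is contained in $A_{f(\xi)}$ for some $f(\xi) < \lambda$. As $\lambda > \aleph_{n-1}$ is regular, there is an ordinal $\delta < \lambda$ of cofinality $\aleph_{n-1}$ such that $f(\xi) < \delta$ for all $\xi < \delta$. The stabilizers of the elements of $\Omega_\delta$ are then bounded subgroups of $A_\delta$. Moreover, if $g$ is a non-trivial element of the summand indexed by $\delta$, then $g\Omega_\delta \cap \Omega_\delta = \emptyset$.

    Let $U$ be the set of basis elements whose stabilizer in $A_\delta$ is unbounded in $A_\delta$. It is disjoint from $\Omega_\delta$. It spans a subcomplex, since if a subgroup fixes $e$, then each basis element occurring in $\partial e$ is fixed by a finite-index subgroup of it. Let $D'$ be the quotient of $D$ by the span of $\Omega_\delta \cup g\Omega_\delta \cup U$, with degrees lowered by one and the sign of the differential reversed. This is a based complex over $A_\delta$ that vanishes in degrees above $n-1$, and all of its stabilizers are bounded in $A_\delta$.

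    We now construct the two maps for $D'$. Let $\eps_0 \colon D_0 \to \Z$ agree with $\eps$ on $\Omega_\delta$ and vanish on all other basis elements. The $A_\delta$-invariant map $\eps_0 \partial \colon D_1 \to \Z$ vanishes on boundaries. It vanishes on $\Omega_\delta$ because $\eps\partial = 0$, and on $g\Omega_\delta \cup U$ because this set spans a subcomplex and is disjoint from $\Omega_\delta$. So it induces a chain map $\eps' \colon D' \to \Z$. Next consider the $A_\delta$-equivariant prism operator $h \colon B_j(A_\delta) \to B_{j+1}(A_\lambda)$,
    \[h(x_0, \dots, x_j) = \sum_{i=0}^j (-1)^i (x_0, \dots, x_i, gx_i, \dots, gx_j).\]
    It satisfies $\partial \phi h + \phi h \partial = g\phi - \phi$ on $B(A_\delta)$, and the right-hand side takes values in the span of $g\Omega_\delta \cup \Omega_\delta$. So $\phi h$ induces a chain map $\phi' \colon B(A_\delta) \to D'$. Finally,
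    \[\eps'\phi'(1) = \eps_0\big(g\phi(1) - \phi(1)\big) = -\eps\phi(1) \neq 0.\]

    Choose a cofinal subset $I \subseteq \delta$ of order type $\omega_{n-1}$, and restrict everything to $A_I \cong A_{\omega_{n-1}}$. All stabilizers remain bounded, which contradicts the inductive hypothesis.
\end{proof}

\begin{theorem}[Theorem \ref{intro:abelian}]
\label{thm:abelian}
    An abelian group $A$ lies in $\HF$ if and only if $|A| \leq \aleph_\omega$.
\end{theorem}

\begin{proof}
    Sufficiency is standard, compare \cite[Section 2]{JKL}. Finitely generated abelian groups lie in $\HF[1]$. By Lemma \ref{lem:directed}, abelian groups of cardinality less than $\aleph_\omega$ lie in $\HF[2]$, and those of cardinality $\aleph_\omega$ lie in $\HF[3]$.

    For necessity, let $\lambda = \aleph_{\omega+1}$, and suppose that $\HF$ contains an abelian group of cardinality at least $\lambda$. Passing to a subgroup, we find one of cardinality $\lambda$. Choose such a group $A$ of least height. A maximal independent set of elements of infinite or prime order in $A$ has cardinality $\lambda$, because $A$ embeds in the divisible hull of the subgroup that it generates. As $\lambda$ is regular and uncountable, $\lambda$ many of these elements have the same order. Thus $A$ contains $A_\lambda$ for some non-trivial cyclic group $C$.

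    Let $A$ act on a finite-dimensional contractible complex $X$ with stabilizers of smaller height. Orienting the cells invariantly, we view $C_*(X)$ as a based complex over $A_\lambda$. Since $X$ is acyclic, there is an equivariant chain map $B(A_\lambda) \to C_*(X)$ that preserves the augmentation. By Lemma \ref{lem:descent}, some cell has an unbounded stabilizer in $A_\lambda$. Its stabilizer in $A$ then has cardinality $\lambda$, which contradicts the choice of $A$.
\end{proof}

\footnotesize

\begin{thebibliography}{DKLT02}

\bibitem[ABJ$^+$09]{ABJLMS}
G.~Arzhantseva, M.~R. Bridson, T.~Januszkiewicz, I.~J. Leary, A.~Minasyan and J.~\'Swi\c{a}tkowski.
Infinite groups with fixed point properties.
\emph{Geom. Topol.} 13 (2009), 1229--1263.

\bibitem[Bro82]{Bro}
K.~S. Brown.
\emph{Cohomology of groups}.
Graduate Texts in Mathematics 87, Springer, 1982.

\bibitem[DKLT02]{DKLT}
W.~Dicks, P.~H. Kropholler, I.~J. Leary and S.~Thomas.
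Classifying spaces for proper actions of locally finite groups.
\emph{J. Group Theory} 5 (2002), 453--480.

\bibitem[Eis10]{Eis}
T.~Eisworth.
Successors of singular cardinals.
In \emph{Handbook of set theory}, Springer, 2010, 1229--1350.

\bibitem[ET26]{ET}
I.~Emmanouil and O.~Talelli.
Complexes of modules over hierarchical groups.
arXiv:2609.36823, 2026.

\bibitem[EHR65]{EHR}
P.~Erd\H{o}s, A.~Hajnal and R.~Rado.
Partition relations for cardinal numbers.
\emph{Acta Math. Acad. Sci. Hungar.} 16 (1965), 93--196.

\bibitem[Far09]{Far}
B.~Farb.
Group actions and Helly's theorem.
\emph{Adv. Math.} 222 (2009), 1574--1588.

\bibitem[FFS25]{FFS}
F.~Fournier-Facio and B.~Sun.
Dimensions of finitely generated simple groups and their subgroups.
arXiv:2503.01987, 2025.

\bibitem[HNN49]{HNN}
G.~Higman, B.~H. Neumann and H.~Neumann.
Embedding theorems for groups.
\emph{J. London Math. Soc.} 24 (1949), 247--254.

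\bibitem[JKL10]{JKL}
T.~Januszkiewicz, P.~H. Kropholler and I.~J. Leary.
Groups possessing extensive hierarchical decompositions.
\emph{Bull. Lond. Math. Soc.} 42 (2010), 896--904.

\bibitem[Kro93]{Kro}
P.~H. Kropholler.
On groups of type $(\mathrm{FP})_\infty$.
\emph{J. Pure Appl. Algebra} 90 (1993), 55--67.

\bibitem[KM98]{KM}
P.~H. Kropholler and G.~Mislin.
Groups acting on finite dimensional spaces with finite stabilizers.
\emph{Comment. Math. Helv.} 73 (1998), 122--136.

\bibitem[LW12]{LW}
W.~L\"uck and M.~Weiermann.
On the classifying space of the family of virtually cyclic subgroups.
\emph{Pure Appl. Math. Q.} 8 (2012), 497--555.

\bibitem[Mit73]{Mit}
B.~Mitchell.
The cohomological dimension of a directed set.
\emph{Canad. J. Math.} 25 (1973), 233--238.

\bibitem[Oso68]{Oso}
B.~L. Osofsky.
Homological dimension and the continuum hypothesis.
\emph{Trans. Amer. Math. Soc.} 132 (1968), 217--230.

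\bibitem[Pet07]{Pet}
N.~Petrosyan.
Jumps in cohomology and free group actions.
\emph{J. Pure Appl. Algebra} 210 (2007), 695--703.

\bibitem[PR23]{PR}
M.~Po\'or and A.~Rinot.
A Shelah group in ZFC.
Preprint, 2023.

\bibitem[She80]{She80}
S.~Shelah.
On a problem of Kurosh, J\'onsson groups, and applications.
In \emph{Word problems II}, North-Holland, 1980, 373--394.

\bibitem[She94]{She94}
S.~Shelah.
\emph{Cardinal arithmetic}.
Oxford Logic Guides 29, Oxford University Press, 1994.

\bibitem[Smi38]{Smi}
P.~A. Smith.
Transformations of finite period.
\emph{Ann. of Math.} 39 (1938), 127--164.

\bibitem[Tod87]{Tod}
S.~Todor\v{c}evi\'c.
Partitioning pairs of countable ordinals.
\emph{Acta Math.} 159 (1987), 261--294.

\end{thebibliography}

\end{document}
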